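\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}

\title{The classification problem for absolutely atomic singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A degeneration of complex curves is atomic if no deformation splits its
singular fiber, and absolutely atomic if this holds for every degeneration
with the same topology. For a large class of numerical types, we give a
combinatorial condition which is necessary and sufficient for some
degeneration of that type to split. We deduce that it is NP-hard to decide
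whether a numerical type admits a splitting. We also prove that Takamura's
conjectural classification of absolutely atomic fibers fails in every genus
$g\geq 111$, with at least $g^{g/8}$ exceptions when $g$ is large. The proof
attaches sections of line bundles to a splitting and compares the degrees of
these bundles with the number of conditions imposed by the nodes of the fiber.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to\Delta$ be a degeneration of complex curves of genus $g$ over a
disc. It is \emph{atomic} if it cannot be deformed into a fibration with two
or more singular fibers. The Morsification conjecture of Xiao and Reid
predicts that the only atomic fibers are reduced curves with one node and
multiples of smooth curves (see \cite{Reid}, \cite{AK} and
\cite[Conj.\ 4.2]{En}). Takamura calls a degeneration \emph{absolutely atomic}
if every topologically equivalent degeneration is atomic. He poses the problem
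of classifying these, and makes the weaker conjecture that the same list is
the answer \cite{T1,T2}.

Splittings were constructed by Moishezon in genus one \cite{Mo}, by Horikawa in
genus two \cite{Ho}, and by Arakawa and Ashikaga for hyperelliptic fibers
\cite{AA}. Takamura gives many sufficient conditions for splitting in terms of
the \emph{numerical type} of the fiber, that is, its dual graph together with
the multiplicities and genera of its components. With these he proves his
conjecture for $g\leq 5$ \cite{T2}; see also \cite[\S 12]{Ok}. We show that the
conjecture is false and that, unless $\mathrm{P}=\mathrm{NP}$, no numerical
criterion which can be checked in polynomial time can take its place.

\begin{corollary}\label{Cmain}
\begin{enumerate}[(i)]
\item It is NP-hard to decide whether some degeneration of a given numerical
type splits. This is so even for relatively minimal fibers with rational
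components, and with all numbers written in unary.
\item Suppose $g=101$ or $g\geq 111$. There is a relatively minimal, absolutely
atomic degeneration of genus $g$ whose singular fiber is neither reduced nor a
multiple fiber. For large $g$, there are at least $g^{g/8}$ topological types
of such degenerations.
\end{enumerate}
\end{corollary}

Part (i) comes from a complete solution of the splitting problem for a class
of numerical types which we call \emph{high cascades}. Our main result
(Theorem \ref{Tcascade}) states that some degeneration of such a type splits if
and only if the multiplicities can be written as $m_i=a_i+b_i$, with $a$ not
identically zero, so that $a$ vanishes at the local minima of the multiplicity
and one of $a$ and $b$ is constant along each edge of the dual graph.

The main difficulty is to rule out splittings for \emph{all} complex structures
on the fiber. Let $R$ be the reduced fiber. At the first order where a
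deformation fails to be equisingular, a component of multiplicity $m$ begins to
separate into $m$ sheets. We show in Theorem \ref{Tobs} that the first few
centered power sums of the positions of these sheets are global sections of
powers of $\CO_X(R)$ on that component, and that they satisfy a matching
condition at each node. A component on which $\CO_X(R)$ has negative degree
therefore imposes equations on its neighbors. If a neighbor carries more nodes
than the degree of these equations, then they hold identically on it, wherever
the nodes lie. For the converse, we use a variant of Takamura's barking
construction \cite{T2}.

\begin{remark}
The bound on the genus in Corollary \ref{Cmain}(ii) is not claimed to be sharp.
All splittings in this paper are holomorphic. We make no claim about splittings
into Lefschetz fibers in the differentiable category.
\end{remark}

\subsection{Notation and background}

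A \emph{degeneration} is a proper holomorphic map $f:X\to\Delta$ with connected
fibers, from a smooth surface to a disc, whose only singular fiber is
$X_0=f^{-1}(0)$. A \emph{deformation} of it is a proper flat map
$(f,\eps):\CX\to\Delta\times\Delta'$ from a complex threefold, such that $\eps$
is a submersion and the restriction to $\eps=0$ is the given degeneration. We
shrink the discs whenever convenient. The deformation is a \emph{splitting} if
there are at least two singular fibers for each small $\eps\neq0$.

We only consider fibers $X_0=\sum_i m_iF_i$ for which $R=\sum_iF_i$ has simple
normal crossings and \emph{components which meet have different
multiplicities}. The dual graph has a vertex $i$ for each component and an edge
for each node. Let $g_i$ be the genus of $F_i$, let $n_{ij}$ be the number of
edges joining $i$ and $j\neq i$, and let $r_i=\sum_jn_{ij}$. Each edge $e$ is
directed from the larger multiplicity to the smaller. We write $e:i\to j$ and
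call $c_e=m_i-m_j$ its \emph{drop}. A \emph{source} is a vertex with no incoming
edge, and a \emph{sink} is a vertex with no outgoing edge.

Let $M_i=\CO_X(R)|_{F_i}$ and $D_k=X_0-kR$. Since $X_0\cdot F_i=0$,
\begin{equation}\label{Edeg}
d_i:=\deg M_i=F_i^2+r_i=\frac1{m_i}\sum_jn_{ij}(m_i-m_j).
\end{equation}
Thus $d_i>0$ at a source and $d_i<0$ at a sink. By adjunction,
\begin{equation}\label{Egenus}
2g-2=\sum_im_i(2g_i-2+r_i).
\end{equation}

In this paper, a \emph{numerical type} is a finite connected graph with at least
one edge, together with integers $m_i\geq1$ and $g_i\geq0$, such that adjacent
multiplicities differ and the right side of \eqref{Edeg} is always an integer.

Two degenerations are \emph{topologically equivalent} if they are identified by
orientation-preserving homeomorphisms of the surfaces and of the discs. Such an
equivalence preserves the numerical type. Indeed, smooth points and nodes of a
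curve are recognized by their embedded topological type, and $m_i$ is the
winding number of $f$ along a meridian of $F_i$. So if no degeneration of type
$\tau$ splits, then every degeneration of type $\tau$ is absolutely atomic.

\section{An obstruction to splitting}

Throughout this section, $K\geq2$ is an integer and $X$ is a degeneration such
that
\begin{equation}\label{Ehyp}
m_i\geq K\ \text{ for all } i,\qquad
H^0(\CO_{D_k})=\CC\ \text{ for } 1\leq k\leq K.
\end{equation}

\subsection{Equisingularity to finite order}

Let $\CX$ be a deformation of $X$. Let $n\geq1$ and let
$\lambda\in\eps\CC[\eps]$. Consider local coordinates $(x,y,\eps)$ on $\CX$ of
one of the following two kinds.
\begin{itemize}
\item The curve $R$ is the piece $y=\eps=0$ of a component $F_i$. Then set
$\rho=y$ and $\mu=y^{m_i}$.
\item The curve $R$ is the union of a piece $y=\eps=0$ of $F_i$ and a piece
$x=\eps=0$ of $F_j$. Then set $\rho=xy$ and $\mu=x^{m_j}y^{m_i}$.
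\end{itemize}
The chart is \emph{adapted} if $f-\lambda(\eps)$ is congruent to a unit times
$\mu$ modulo $\eps^n$. We say that $\CX$ is \emph{$n$-equisingular} if, for some
$\lambda$, adapted charts cover $R$. Every deformation is $1$-equisingular.

\begin{lemma}\label{Lfinite}
If $\CX$ is a splitting, then there is a largest $n$ for which it is
$n$-equisingular.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the critical locus of $(f,\eps)$. By properness, its image is an
analytic curve in $\Delta\times\Delta'$. This curve meets $\eps=0$ only at the
origin and has at least two points over each small $\eps\neq0$. It therefore
contains two arcs $(t_1(s),s^N)$ and $(t_2(s),s^N)$ through the origin with
$t_1\neq t_2$. After replacing $s$ by a power, both lift to arcs in $\Sigma$
centered at points of $R$.

Suppose $\CX$ is $n$-equisingular. Near a point of $R$, choose an adapted chart
in which $y$ vanishes at that point. Then $y\,\partial f/\partial y$ is a unit
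times $\mu$ modulo $\eps^n$, so
$f-\lambda\in(\partial f/\partial y,\eps^n)$. Restricting to the two arcs gives
$t_1\equiv\lambda(s^N)\equiv t_2\pmod{s^{Nn}}$. This bounds $n$.
\end{proof}

Now suppose that $\CX$ is $n$-equisingular. In an adapted chart, define
\[
\CJ=\bigl(\mu,\ \eps^n\mu\rho^{-1},\ \dots,\ \eps^{Kn}\mu\rho^{-K},\
\eps^{Kn+1}\bigr).
\]
The generators are holomorphic because all multiplicities are at least $K$.

\begin{lemma}\label{Lideal}
\begin{enumerate}[(i)]
\item Along $F_i$, the ideal $(y,\eps^n)$ does not depend on the adapted chart.
\item The ideal $\CJ$ does not depend on the adapted chart.
\item After adding a multiple of $\eps^n$ to $\lambda$, one has
$f-\lambda\in\CJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}[(i)]
\item At a smooth point of $R$, this ideal is generated by $\eps^n$ and the
derivatives of $f-\lambda$ of order less than $m_i$ along the fibers of $\eps$.
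At a node, let $y'$ be the corresponding coordinate of a second chart. Its class
in $\CO_\CX/(y,\eps^n)$ vanishes for $x\neq0$. This sheaf is free over the
functions of $x$, so the class is zero.

\item By (i), two charts at a node are related by $y'=uy+v\eps^n$ and
$x'=u'x+v'\eps^n$, with $u$ and $u'$ units. So
$\eps^{kn}x'^{\,m_j-k}y'^{\,m_i-k}$ is a combination of the monomials
\[
\eps^{(k+\alpha+\beta)n}x^{m_j-k-\alpha}y^{m_i-k-\beta},
\qquad \alpha,\beta\geq0.
\]
Let $k'=k+\alpha+\beta$. Such a monomial is divisible by
$\eps^{k'n}\mu\rho^{-k'}$ if $k'\leq K$, and by $\eps^{Kn+1}$ otherwise. The
argument at a smooth point is the same, without the variable $x$.

\item Let $n\leq q\leq Kn$ and $k=\lfloor q/n\rfloor$. Since $\CJ$ is locally a
monomial ideal, one sees that multiplication by $\eps^q$ gives an isomorphism
\[
\CO_{D_k}\ \simeq\ \bigl(\CJ+(\eps^q)\bigr)\big/\bigl(\CJ+(\eps^{q+1})\bigr).
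\]
Suppose $f-\lambda\in\CJ+(\eps^q)$, as is the case for $q=n$. Its class is a
global function on $D_k$, which is constant by \eqref{Ehyp}. Adding this constant
times $\eps^q$ to $\lambda$ gives $f-\lambda\in\CJ+(\eps^{q+1})$. The claim
follows by induction, because $\eps^{Kn+1}\in\CJ$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Power sums}

A \emph{configuration} of size $m$ is a formal sum $\nu=[z_1]+\dots+[z_m]$ of
complex numbers. Its \emph{centered power sums} are
\[
p_k(\nu)=\sum_{\alpha=1}^m\Bigl(z_\alpha-\frac{z_1+\dots+z_m}{m}\Bigr)^k.
\]
Suppose that sections $p_{i,k}\in H^0(F_i,M_i^{k})$ are given for
$2\leq k\leq K$. A configuration $\nu$ of size $m_i$ \emph{represents $F_i$ at a
point $P$} if, for some basis $\xi$ of the fiber of $M_i$ at $P$,
\[
p_{i,k}(P)=p_k(\nu)\,\xi^k\qquad(2\leq k\leq K).
\]
This property is preserved by invertible affine transformations of $\CC$. If two
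configurations represent $F_i$ at $P$, then after applying such a transformation
to one of them, they have the same ordinary power sums in degrees $0,\dots,K$.

\begin{theorem}\label{Tobs}
Suppose $X$ satisfies \eqref{Ehyp} and admits a splitting. Then there are
sections $p_{i,k}\in H^0(F_i,M_i^k)$, for all $i$ and $2\leq k\leq K$, with the
following properties.
\begin{enumerate}[(i)]
\item Let $P$ be the node of an edge $e:i\to j$. If $\nu$ represents $F_j$ at
$P$, then $\nu+c_e[z]$ represents $F_i$ at $P$ for some $z\in\CC$.
\item At least one of the sections $p_{i,2}$ is non-zero.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $n$ as in Lemma \ref{Lfinite} and $\lambda$ as in Lemma \ref{Lideal}(iii).
In a small adapted chart, write
\begin{equation}\label{Eexp}
f-\lambda\equiv\sum_{k=0}^K\phi_k\,\eps^{kn}\mu\rho^{-k}\pmod{\eps^{Kn+1}}.
\end{equation}
Reduction modulo $\eps$ shows that $\phi_0$ is a unit. Define
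\[
\Psi(T)=\sum_{k=0}^K(\phi_k/\phi_0)|_R\ T^k.
\]
In a chart of the first kind, $\phi_k|_R$ is the coefficient of
$\eps^{kn}y^{m_i-k}$ in the Taylor expansion of $f-\lambda$ in $y$ and $\eps$. So
$\Psi$ depends only on the chart. A chart of the second kind gives the chart
$(x,\rho,\eps)$ of the first kind along $F_i$ away from the node, with the same
$\Psi$, and similarly along $F_j$.

At a point of $F_i$, factor
\[
\Psi(T)=\prod_{\alpha=1}^{m_i}(1-z_\alpha T),
\]
where some $z_\alpha$ may be zero. This is possible since $K\leq m_i$. Let
$\omega_i=\sum[z_\alpha]$. By Newton's identities, $p_k(\omega_i)$ is a
polynomial in the coefficients of $T,\dots,T^k$ in $\Psi$. In particular, it is
holomorphic on the part of $F_i$ in the chart, including at a node.

Consider two charts of the first kind, related by $y=uy'+v\eps^n$ as in Lemma
\ref{Lideal}(i). Substitution in \eqref{Eexp} gives
\[
\Psi'(T)\equiv\Bigl(1+\frac{vT}{u}\Bigr)^{m_i}\Psi\Bigl(\frac{T}{u+vT}\Bigr)
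=\prod_{\alpha=1}^{m_i}\Bigl(1-\frac{z_\alpha-v}{u}\,T\Bigr)\pmod{T^{K+1}}.
\]
So $p_k(\omega_i')=u^{-k}p_k(\omega_i)$ for $k\leq K$. Since $\rho^{-1}$ is a
local frame of $\CO_X(R)$, the expressions $p_k(\omega_i)\rho^{-k}$ glue to a
section $p_{i,k}$ of $M_i^k$.

At the node $P$ of $e:i\to j$, the configurations $\omega_i$ and $\omega_j$ come
from the same polynomial, so
\begin{equation}\label{Enode}
\omega_i=\omega_j+c_e[0].
\end{equation}
If $\nu$ represents $F_j$ at $P$, then after an affine transformation it has the
same power sums as $\omega_j$ up to degree $K$. Then $\nu+c_e[0]$ has the same
power sums as $\omega_i$ up to degree $K$. This proves (i).

Suppose that all $p_{i,2}$ vanish. By \eqref{Enode}, the configurations
$\omega_i$ and $\omega_j$ at $P$ have the same ordinary power sums $s_1$ and
$s_2$. Thus
\[
s_1^2/m_i=s_2=s_1^2/m_j.
\]
Since $m_i\neq m_j$, we get $s_1=0$, which means that $\phi_1(P)=0$. Write
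$\phi_1/\phi_0\equiv x\psi+y\chi\pmod\eps$ near $P$. Then \eqref{Eexp} gives
\[
f-\lambda\equiv\phi_0\,\bigl(x+\eps^n\chi/m_j\bigr)^{m_j}
\bigl(y+\eps^n\psi/m_i\bigr)^{m_i}\pmod{\eps^{n+1}}.
\]
At a smooth point of $R$ one has
$f-\lambda\equiv\phi_0\bigl(y+\eps^n\phi_1/(m_i\phi_0)\bigr)^{m_i}$ modulo
$\eps^{n+1}$. So $\CX$ is $(n+1)$-equisingular, contrary to the choice of $n$.
This proves (ii).
\end{proof}

For $0<c<m$, let $\gamma_k(m,c)=p_k\bigl((m-c)[1]+c[0]\bigr)$. With $q=c(m-c)$,
\begin{equation}\label{Egamma}
\gamma_2=\frac qm,\qquad \gamma_3=\frac{q(2c-m)}{m^2},\qquad
\frac{\gamma_4}{\gamma_2^2}=\frac mq-\frac3m.
\end{equation}

\begin{lemma}\label{Lsink}
In Theorem \ref{Tobs}, suppose $j$ is a sink. Then $p_{j,k}=0$ for all $k$. If
$P$ is the node of an edge $e:i\to j$, there is an element $u_P$ of the fiber of
$M_i$ at $P$ such that
\[
p_{i,k}(P)=\gamma_k(m_i,c_e)\,u_P^k\qquad(2\leq k\leq K).
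\]
\end{lemma}

\begin{proof}
The sections $p_{j,k}$ vanish because $d_j<0$. So $m_j[0]$ represents $F_j$ at
$P$, and $m_j[0]+c_e[z]$ represents $F_i$ at $P$ for some $z$.
\end{proof}

We will twice use the following fact. If $\alpha$ and $\beta$ are sections of
$M_i^2$ and $M_i^3$ with $\beta^2=\alpha^3$, then $\alpha=\sigma^2$ and
$\beta=\sigma^3$ for a section $\sigma$ of $M_i$. Indeed, if $\alpha\neq0$, then
$\sigma=\beta/\alpha$ is holomorphic because its square is.

\section{The case of cascades}

A numerical type is a \emph{cascade} if it has the following properties.
\begin{itemize}
\item There is exactly one source, denoted $0$, and it is adjacent to a sink.
\item If $i$ is neither the source nor a sink, then $d_i=0$.
\item If $i$ is not a sink, then $g_i=0$.
\end{itemize}
Every vertex of a cascade lies on a directed path from the source to a sink. Let
$m=m_0$ and $h=m-\min_i m_i$. All drops are at most $h$, and every directed path
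has at most $h$ edges. Let $E$ be the number of edges, and let $\varrho$ be $E$
divided by the smallest non-zero $n_{ij}$. The cascade is \emph{high} if the
drops have greatest common divisor $1$ and
\[
m>54\,\varrho\,h^4.
\]

A \emph{labeling} of a cascade is a collection of integers $a_i$, not all zero,
such that $a_i=0$ at every sink and
\[
a_i-a_j\in\{0,c_e\}\qquad\text{for every edge } e:i\to j.
\]
Labels do not increase along directed paths, so $0\leq a_i\leq a_0\leq h$ and
$a_0>0$.

In this section, $K=h+2$. In a high cascade all multiplicities exceed $K$. Also
$d_0\leq hE/m$ by \eqref{Edeg}, so every neighbor $j$ of the source satisfies
\begin{equation}\label{Emany}
n_{0j}\ \geq\ E/\varrho\ >\ 54h^3d_0\ \geq\ \max(6,K)\,d_0.
\end{equation}
It follows from \eqref{Edeg} that $F_i^2\leq-2$ for all $i$. So a degeneration
whose type is a high cascade is relatively minimal.

\subsection{A connectedness result}

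\begin{lemma}\label{Lconn}
If the type of $X$ is a high cascade, then $X$ satisfies \eqref{Ehyp}.
\end{lemma}

\begin{proof}
Let $1\leq k\leq K$, so that $k\leq3h$. By Ramanujam's lemma
\cite[II.12]{BHPV}, one has $H^0(\CO_{D_k})=\CC$ provided that $W\cdot W'>0$ for
every decomposition $D_k=W+W'$ into non-zero effective divisors. Suppose that
$W\cdot W'\leq0$ for such a decomposition. Write $W=\sum w_iF_i$, and for
$e:i\to j$ let $N_e=m_jw_i-m_iw_j$. By \eqref{Edeg},
\[
-W^2=\sum_{e}\frac{N_e^2}{m_im_j},\qquad W\cdot R=\sum_e\frac{c_eN_e}{m_im_j}.
\]
Therefore
\begin{equation}\label{EWW}
W\cdot W'=-W^2-k\,W\cdot R=\sum_{e:i\to j}\frac{N_e(N_e-kc_e)}{m_im_j}.
\end{equation}

Since $m^2/2\leq m_im_j\leq m^2$, each term of \eqref{EWW} is at least
$-(kh)^2/(2m^2)$. Parallel edges give equal terms, and the sum is not positive.
So each term is at most $\varrho(kh)^2/(2m^2)$. It follows that
$N_e(N_e-kc_e)\leq\varrho(kh)^2/2$, and hence
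\[
|N_e|\leq2\varrho kh\leq B,\qquad\text{where } B=6\varrho h^2.
\]

Let $\theta_i=w_i/m_i$. Then $\theta_i-\theta_j=N_e/(m_im_j)$, so
$|\theta_i-\theta_0|\leq2hB/m^2$ for all $i$. Also
$w_i-w_j-c_e\theta_i=N_e/m_i$. Thus, for every edge,
\begin{equation}\label{Eclose}
|w_i-w_j-c_e\theta_0|\leq\frac{2B}m+\frac{2h^2B}{m^2}\leq\eta,
\qquad\text{where } \eta=\frac{3B}m<\frac1{3h^2}.
\end{equation}

The number $1$ is a sum of at most $2h$ drops, taken with signs and repetitions.
To see this, fix a drop $c$; we may assume $c>1$. The drops generate $\ZZ/c$, so
some sum of fewer than $c$ drops is congruent to $1$ modulo $c$. Now subtract at
most $h$ copies of $c$.

By \eqref{Eclose}, it follows that $\theta_0$ is within $2h\eta$ of $0$ or $1$.
The same estimates hold for $W'$, and the values of $\theta_0$ for $W$ and $W'$
add up to less than $1$. Interchanging $W$ and $W'$ if necessary, we may assume
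$\theta_0\leq2h\eta$. Then \eqref{Eclose} gives $|w_i-w_j|\leq3h^2\eta<1$ on
every edge. So all $w_i$ equal the same integer $w>0$, and $N_e=-c_ew$. Every
term of \eqref{EWW} is then positive, which is a contradiction.
\end{proof}

\subsection{No splitting without a labeling}

\begin{lemma}\label{Lnec}
Suppose the type of $X$ is a high cascade $\tau$. If $X$ admits a splitting, then
$\tau$ has a labeling.
\end{lemma}

\begin{proof}
By Lemma \ref{Lconn}, Theorem \ref{Tobs} applies. We attach a configuration
$\nu_i$ to each vertex and read off the labeling from these.

First let $j\neq0$. If $j$ is a sink, then $\nu_j=m_j[0]$ represents $F_j$ at
every point. Otherwise $M_j$ is trivial, so the $p_{j,k}$ are constant, and a
configuration which represents $F_j$ at one point does so at every point. Choose
a directed path from $j$ to a sink. It has at most $h-1$ edges. Applying Theorem
\ref{Tobs}(i) along it, starting from the sink, gives a configuration $\nu_j$
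which represents $F_j$ at every point. It is supported on at most $h$ points, one
of which has multiplicity at least $m-h$.

Next consider the source. Let $j$ be a sink adjacent to it, let $c=m-m_j$, and
let $\gamma_k=\gamma_k(m,c)$. Both $\gamma_2$ and $\gamma_3$ are non-zero by
\eqref{Egamma}. By Lemma \ref{Lsink}, the section
$(p_{0,3}/\gamma_3)^2-(p_{0,2}/\gamma_2)^3$ of $M_0^6$ vanishes at the $n_{0j}$
points of $F_0\cap F_j$. By \eqref{Emany}, it is zero. So
$p_{0,2}=\gamma_2\sigma^2$ and $p_{0,3}=\gamma_3\sigma^3$ for a section $\sigma$
of $M_0$, and $\sigma(P)=u_P$ at each of these points. A second use of
\eqref{Emany} gives
\[
p_{0,k}=\gamma_k\sigma^k\qquad(2\leq k\leq K).
\]
Let $\nu_0=(m-c)[1]+c[0]$ if $\sigma\neq0$, and let $\nu_0=m[0]$ if $\sigma=0$.
Then $\nu_0$ represents $F_0$ at all but at most $d_0$ points.

Suppose there is an edge $e:i\to j$. By \eqref{Emany}, there is a point of
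$F_i\cap F_j$ at which $\nu_i$ represents $F_i$. By Theorem \ref{Tobs}(i), some
$\nu_j+c_e[z]$ also represents $F_i$ there. After an affine transformation, these
two configurations have the same power sums in degrees $0,\dots,K$. If $\nu_i$ is
supported on at most two points, then together they are supported on at most
$h+3=K+1$ points. They are then equal, by the non-vanishing of the Vandermonde
determinant, and so $\nu_j$ is also supported on at most two points. By induction
from the source, this applies to every edge. Thus $\nu_i$ is always an affine
transform of some $\nu_j+c_e[z]$.

Each $\nu_i$ has a point of multiplicity at least $m-h$, and its other points
have total multiplicity at most $h<m-h$. Let $a_i$ be this total. Then $a_i=0$ at
each sink. For $e:i\to j$, one has $a_i=a_j$ if $z$ is the point of large
multiplicity of $\nu_j$, and $a_i=a_j+c_e$ otherwise. If all $a_i$ were zero,
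then all $p_{i,2}$ would vanish, contrary to Theorem \ref{Tobs}(ii). So $(a_i)$
is a labeling.
\end{proof}

\subsection{Construction of splittings}

The next lemma is a variant of the barking families of \cite{T2}. When all $a_i$
are zero, it is a case of Winters's existence theorem \cite{Wi}.

\begin{lemma}\label{Lbark}
Let $\tau$ be a numerical type with $\gcd_i(m_i)=1$. Write $m_i=a_i+b_i$ with
$a_i\geq0$ and $b_i\geq2$. Suppose that $a_i=a_j$ or $b_i=b_j$ on each edge, and
that $g_i=0$ and $d_i\geq0$ whenever $a_i>0$. Then there is a degeneration of
type $\tau$. If some vertex has $a_i>0$ and $r_i\geq3$, then there is one which
splits.
\end{lemma}

\begin{proof}
For each $i$, choose a curve $F_i$ of genus $g_i$ with a marked point $P$ for
each edge at $i$. Let $j(P)$ be the other end of that edge. The divisor
$\sum_P(m_{j(P)}-m_i)P$ has degree $-m_id_i$. So it is the divisor of a
meromorphic section $\zeta_i$ of $M_i^{-m_i}$, for some line bundle $M_i$ of
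degree $d_i$. If $a_i>0$, choose a section $\sigma_i$ of $M_i$ which vanishes at
no marked point. Let $w$ denote a point of the total space of $M_i$. Away from
the marked points, define
\begin{equation}\label{Ef}
f=\zeta_i\,w^{b_i}(w+\eps\sigma_i)^{a_i},
\end{equation}
where the last factor is omitted if $a_i=0$.

Near each marked point, trivialize $M_i$, using $\sigma_i$ as the frame if
$a_i>0$. Consider an edge $e$ joining $i$ and $j$. Since $m_i\neq m_j$, there are
coordinates $x$ on $F_i$ and $y$ on $F_j$, centered at the marked points of $e$,
with $\zeta_i=x^{m_j-m_i}$ and $\zeta_j=y^{m_i-m_j}$. On the space with
coordinates $(x,y,\eps)$, set
\begin{align*}
w&=xy, & f&=x^{b_j}y^{b_i}(xy+\eps)^{a_i} &&\text{if } a_i=a_j,\\
w&=xy-\eps, & f&=x^{a_j}y^{a_i}(xy-\eps)^{b_i} &&\text{if } b_i=b_j.
\end{align*}
Where $x\neq0$, the functions $(x,w,\eps)$ are coordinates, and in them $f$ is
given by \eqref{Ef}. The same holds for $F_j$ where $y\neq0$.

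Choose $r>0$ so that the closed coordinate discs of radius $2r$ are defined and
disjoint. Give each $M_i$ a metric in which the chosen frames have length one on
these discs, and let $0<\delta<r^2/2$. Within the region $|w|<\delta$,
$|\eps|<\delta$, let $U_i$ be the part of $M_i\times\CC$ over the complement of
the closed discs of radius $r$, and let $V_e$ be the set where $|x|,|y|<2r$. The
subsets $|x|>r$ and $|y|>r$ of $V_e$ are disjoint, because $|xy|<r^2$. Glue them
to the parts of $U_i$ and $U_j$ over the corresponding annuli, using $(x,w,\eps)$
and $(y,w,\eps)$. This gives a complex threefold with a holomorphic function $f$
and a submersion $\eps$.

The subset where $|w|\leq\delta/2$ and $|\eps|\leq\delta/2$ is compact. On
$\eps=0$, the function $f$ vanishes exactly where $w=0$, and its divisor has type
$\tau$. So for small $\kappa$, the map $(f,\eps)$ is proper from
\[
\CX=\{\,|w|<\delta/2,\ |f|<\kappa,\ |\eps|<\kappa\,\}
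\]
to the bidisc of radius $\kappa$. Its fibers are curves, so it is flat. The
fibers over $\eps=0$ are connected, by Stein factorization, since the central one
is connected and $\gcd_i(m_i)=1$. Thus $\CX$ is a deformation of a degeneration
of type $\tau$.

For every $\eps$, the fiber $f=0$ is singular, since $b_i\geq2$. Suppose $a_i>0$
and $r_i\geq3$. The rational function $\varphi=\zeta_i\sigma_i^{m_i}$ on
$F_i\simeq\mathbb P^1$ has a zero or a pole at each marked point. So
$d\varphi/\varphi$ has at least three poles, and therefore has a zero $Q$. The
value $\varphi(Q)$ is finite and non-zero. We may take $r$ so small that $Q$ lies
outside the discs. Writing $w=s\sigma_i$ near $Q$ gives
$f=\varphi\,s^{b_i}(s+\eps)^{a_i}$. For small $\eps\neq0$, this function has a
critical point over $Q$ at $s=-b_i\eps/m_i$, with non-zero critical value. So
$\CX$ is a splitting.
\end{proof}

\subsection{The main result for cascades}

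\begin{theorem}\label{Tcascade}
Let $\tau$ be a high cascade. There exist degenerations of type $\tau$. If $\tau$
has a labeling, then one of them splits. If $\tau$ has no labeling, then all of
them are absolutely atomic.
\end{theorem}

\begin{proof}
The multiplicities have greatest common divisor $1$ because the drops do.
Existence is Lemma \ref{Lbark} with all $a_i=0$. A labeling satisfies the
hypotheses of Lemma \ref{Lbark}, with $a_0>0$ and with $r_0\geq3$ by
\eqref{Emany}. The last statement follows from Lemma \ref{Lnec}.
\end{proof}

Since $3$-colorability of graphs is NP-complete \cite{GJ}, the next result
implies part (i) of Corollary \ref{Cmain}.

\begin{corollary}\label{Chard}
Let $H$ be a non-empty finite simple graph with no isolated vertex. One can
construct in polynomial time, with all numbers in unary, a high cascade $\tau_H$
with rational components such that some degeneration of type $\tau_H$ splits if
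and only if $H$ is $3$-colorable.
\end{corollary}

\begin{proof}
We first construct a simple directed graph $G$, and assign to each vertex $i$ a
depth, which will be $m-m_i$. Start with a source $O$ of depth $0$, sinks $S$ and
$S'$ of depths $7$ and $25$, and an edge $O\to S$. Each path below is specified
by its sequence of drops, and has its own new interior vertices.

For each vertex $\alpha$ of $H$, add a vertex $Z_\alpha$ of depth $22$ and a path
$(1,1,1)$ from $Z_\alpha$ to $S'$. For each edge of $H$, order its ends as
$\alpha,\beta$. Add three new vertices $U,V,W$ of depths $6,7,8$, edges
$U\to V\to W$, and the following four paths:
\begin{center}
\begin{tabular}{ll}
from $O$ to $U$, & with drops $(2,2,2)$;\\
from $V$ to $S'$, & with nine drops equal to $2$;\\
from $U$ to $Z_\alpha$, & with drops $(3,3,10)$;\\
from $W$ to $Z_\beta$, & with drops $(3,3,8)$.
\end{tabular}
\end{center}

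Suppose $a$ is a labeling of $G$. The edge $O\to S$ forces $a_O=7$. So all labels
lie between $0$ and $7$, and $a$ is constant along edges of drop $8$ or $10$. For
each edge of $H$, the four paths show that $a_U$ is odd, that $a_V$ is even, and
that
\[
a_U\equiv a_{Z_\alpha},\qquad a_W\equiv a_{Z_\beta}\pmod3.
\]
Thus $a_U-a_V=1$ and $a_U-a_W\in\{1,2\}$. So
$\alpha\mapsto a_{Z_\alpha}\bmod3$ is a proper coloring of $H$.

Conversely, given a proper coloring, let $a_{Z_\alpha}\in\{0,1,2\}$ be the color
of $\alpha$. Let $a_O=7$ and $a_S=a_{S'}=0$. For each edge of $H$, choose
$a_U\in\{3,5,7\}$ congruent to $a_{Z_\alpha}$ modulo $3$, let $a_V=a_U-1$, and
choose $a_W\in\{a_U-1,a_U-2\}$ congruent to $a_{Z_\beta}$ modulo $3$. Then
$a_U-a_{Z_\alpha}$ and $a_W-a_{Z_\beta}$ lie in $\{0,3,6\}$. On each of the
paths, the difference between the end labels is a sum of some of the drops. So
these values extend to a labeling of $G$.

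It remains to choose $m$ and to replace each edge of $G$ by parallel edges, which
does not affect labelings. Let $q$ be the number of edges of $G$. For each edge,
choose a directed path through it from $O$ to a sink. Let $t_e$ be the number of
chosen paths which contain $e$, so that $1\leq t_e\leq q$. Let
\[
m=540\cdot25^4q^2+1,\qquad L=840\,m(m-7)(m-25).
\]
Every drop divides $840$. Replace $e$ by $Lt_e/c_e$ parallel edges, and let all
$g_i=0$.

By \eqref{Edeg}, $m_id_i$ is $L$ times the number of chosen paths which start at
$i$, minus $L$ times the number which end there. So $d_i$ is an integer at $O$,
$S$ and $S'$, and is zero elsewhere. We obtain a cascade $\tau_H$ with $h=25$ and
$\varrho\leq10q^2$. Some drop equals $1$, so $\tau_H$ is high. It has $O(q^8)$
edges and multiplicities $O(q^2)$. The result follows from Theorem
\ref{Tcascade}.
\end{proof}

\section{The case of multiplicities $8,7,6,4$}

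We now apply Theorem \ref{Tobs} with $K=4$ to fibers of small multiplicity. Call
a numerical type \emph{special} if its multiplicities are $8$, $7$, $6$ and $4$,
and the following conditions hold.
\begin{itemize}
\item Each vertex of multiplicity $8$ has genus zero. It has $14$ edges to
vertices of multiplicity $7$, three edges to vertices of multiplicity $6$, and
one edge to a vertex of multiplicity $4$.
\item Each vertex of multiplicity $7$, $6$ or $4$ has respectively $7$, $3$ or
$1$ edges, all of which go to vertices of multiplicity $8$.
\end{itemize}
By \eqref{Edeg}, components of multiplicity $8,7,6,4$ have self-intersection
$-15$, $-8$, $-4$, $-2$ respectively. Those of multiplicity $8$ are sources with
$d_i=3$, and the others are sinks with $d_i=-1$. The smallest special graph
$\Gamma_1$ has five vertices, of multiplicities $8,7,7,6,4$, and $18$ edges.

\subsection{No non-constant functions}

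\begin{lemma}\label{Lspecial}
If the type of $X$ is special, then $X$ satisfies \eqref{Ehyp} with $K=4$.
\end{lemma}

\begin{proof}
Suppose $W$ is an effective divisor and $Y$ is a smooth compact curve, such that
$W$ has positive degree on each component of $Y$. The exact sequence
\[
0\to\CO_Y(-W)\to\CO_{W+Y}\to\CO_W\to0
\]
shows that $H^0(\CO_{W+Y})$ injects into $H^0(\CO_W)$.

Let $F,A,B,C$ be the sums of the components of multiplicity $8,7,6,4$. Each is a
smooth curve. The divisor $F+A+B$ is reduced and connected, so it has only
constant functions. Add to it, in turn, the curves $F,A,B,F,A,F$. The relevant
degrees are $2,6,2,4,5,3$, and the result is $4F+3A+2B=D_4$.

For $k=3,2,1$, the divisor $D_{k+1}$ has degree $k+1$ on each component of the
smooth curve $A+B+C$. The divisor $D_{k+1}+A+B+C=D_k-F$ has degree $15-3k$ on
each component of $F$. All these degrees are positive, so
$H^0(\CO_{D_k})=\CC$ for $1\leq k\leq4$.
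\end{proof}

\subsection{The main result for special types}

\begin{theorem}\label{Tspecial}
Every degeneration of special type is absolutely atomic.
\end{theorem}

\begin{proof}
Suppose a degeneration of special type splits. By Lemma \ref{Lspecial}, Theorem
\ref{Tobs} applies with $K=4$. The sections $p_{j,k}$ vanish at the sinks. Fix a
source $i$, and write $p_k=p_{i,k}$ and $\gamma_k=\gamma_k(8,1)$. The bundle
$M_i^k$ has degree $3k$.

By Lemma \ref{Lsink}, the section $p_4-(\gamma_4/\gamma_2^2)p_2^2$ vanishes at the
$14$ nodes of drop $1$. It has degree $12$, so it is zero. The other four nodes
of $F_i$ have drop $2$ or $4$. For $c=1,2,4$ one has $c(8-c)=7,12,16$, so the
ratios $\gamma_4(8,c)/\gamma_2(8,c)^2$ are distinct by \eqref{Egamma}. Therefore
$u_P=0$ at these four nodes, and both $p_2$ and $p_3$ vanish there.

The section $(p_3/\gamma_3)^2-(p_2/\gamma_2)^3$ has degree $18$. It vanishes at
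the $14$ nodes of drop $1$, and to order at least two at the other four. So it is
zero, and $p_2=\gamma_2\sigma^2$ for a section $\sigma$ of $M_i$. This section has
degree $3$ and four zeros, so $\sigma=0$.

Thus $p_{i,2}=0$ for every vertex $i$, contrary to Theorem \ref{Tobs}(ii).
\end{proof}

We can now prove part (ii) of Corollary \ref{Cmain}.

\begin{corollary}\label{Ccount}
If $g=101$ or $g\geq111$, there is an absolutely atomic degeneration of genus $g$
and of special type. For large $g$, there are at least $g^{g/8}$ topological
types of them.
\end{corollary}

\begin{proof}
Every special type is realized, by Lemma \ref{Lbark} with all $a_i=0$. By Theorem
\ref{Tspecial}, it suffices to find and count special types of genus $g$.

A connected covering graph of $\Gamma_1$ of degree $s$ is special. If all $g_i$
are zero, then \eqref{Egenus} gives
\[
2g-2=s(8\cdot16+2\cdot7\cdot5+6-4)=200s,
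\]
so $g=100s+1$. Raising the genus of a sink by one raises $g$ by $7$, $6$ or $4$.
Every integer which is at least $10$ is a sum of these numbers. Taking $s=1$
proves the first claim.

For the second, let $s=\lfloor(g-11)/100\rfloor$. A covering of $\Gamma_1$ with
$s$ numbered sheets is given by a permutation for each of the $18$ edges. Assign
the identity to the four edges of a spanning tree, and a fixed $s$-cycle to one
more edge. This leaves $(s!)^{13}$ choices, all of which give connected
coverings. One recovers the choice from the covering graph, the images in
$\Gamma_1$ of its $18s$ edges, and the source which lies on the first sheet. So
there are at least $(s!)^{13}/(s\cdot18^{18s})$ isomorphism classes of graphs
with multiplicities, and each supports a special type of genus $g$. This number
exceeds $g^{g/8}$ for large $g$, since $13/100>1/8$.
\end{proof}

\begin{remark}
Place each vertex $i$ of a cascade at the point $m_i$ of the real line. For a
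labeling $(a_i)$, the points $m_i-2a_i$ give a different placement with the same
edge lengths and the same positions for the sinks. Every such placement arises in
this way. So Theorem \ref{Tcascade} says that no degeneration of a high cascade
splits exactly when its dual graph, with the sinks pinned, is globally rigid on
the line. From this point of view, Corollary \ref{Chard} is a relative of Saxe's
theorem that embedding a graph in the line with prescribed edge lengths is
strongly NP-hard \cite{Sa}.
\end{remark}

\end{document}
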